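# Convex hulls in Cartan–Hadamard manifolds: compactness in infinite dimensions and linear volume growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov asked whether the closed convex hull of a compact set in a complete CAT(0) space is compact. Goodwin recently found a singular counterexample. We settle the Riemannian case: the answer is yes in every Cartan–Hadamard manifold modelled on a Hilbert space. The proof combines a dimension-free estimate under a lower curvature bound with a local-to-global theorem valid in all complete CAT(0) spaces. We also prove that in pinched negative curvature the convex hull of $N$ points has volume $O(N)$. This is the optimal order, and it improves bounds of Bowditch and Borbély. The compactness proofs use barriers similar in form to the interpolating function $d_\Omega^2+\lambda d_D$ of Ghomi and Stavroulakis.

## 1. Introduction

A *Hadamard space* is a complete CAT(0) space. A *Cartan–Hadamard manifold* is a smooth, complete, simply connected Riemannian manifold with sectional curvature $K\le 0$. We allow it to be modelled on a Hilbert space of any dimension, with a metric that induces the Hilbert topology on each tangent space. Such a manifold is a Hadamard space, and its exponential maps are diffeomorphisms [La, Chs. IX, XI].

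We write $\operatorname{conv}A$ for the smallest convex set containing $A$, and $d_A$ for the distance to $A$.

### Compactness

Say that a Hadamard space has the *compact hull property* if the closed convex hull of every compact subset is compact. Gromov [Gr, 6.B₁(f)] asked whether this always holds; see also [Mo].

The property holds in proper spaces, in Hilbert space (Mazur's theorem), and more generally whenever every finite set can be approximated by subsets of compact convex sets. That argument is not available for a general Riemannian metric. Lytchak and Petrunin [LP] showed that in a generic finite-dimensional manifold, the hull of three points not on a geodesic already has full dimension.

In the negative direction, Basso, Krifka and Soultanis [BKS] gave a counterexample among spaces with a conical bicombing. In September 2026, Goodwin [Go] gave a CAT(0) counterexample. Lytchak [Ly] simplified it and showed that three points suffice. These CAT(0) examples are Euclidean cones over infinite metric graphs. To my knowledge, the Riemannian case has remained open, even for bounded curvature.

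**Theorem A.** *In every Cartan–Hadamard manifold, of finite or infinite dimension, the closed convex hull of a compact set is compact. The same holds in every Hadamard space whose curvature is locally bounded below in the sense of Alexandrov.*

No uniform lower bound is assumed. This matters because, in infinite dimensions, continuity of the curvature gives no bound on a large ball. Theorem A follows from the next two results.

Let $\operatorname{bar}(A)$ be the set of barycenters of finitely supported probability measures on $A$, and let $\operatorname{bar}^k$ be the $k$-th iterate of this operation. "Curvature $\ge -b^2$" means either the sectional curvature bound or Alexandrov's triangle comparison.

**Theorem B.** *Let $X$ be a Hadamard space of curvature $\ge -b^2$, and let $A\subset X$ be nonempty with diameter at most $D$, where $b,D>0$.*

*(a) For every $k\ge1$, each point of $\operatorname{conv}A$ is at distance less than $4bD^2/\sqrt k$ from $\operatorname{bar}^k(A)$.*

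*(b) Given $\varepsilon>0$, put $k=\lceil 64b^2D^2/\varepsilon^2\rceil$ and $m=\lceil 4k^2/\varepsilon^2\rceil$. Each point of $\operatorname{conv}A$ is within $\varepsilon D$ of the convex hull of at most $m^k$ points of $A$. If $A$ has $N$ points, then $\operatorname{conv}A$ is covered by $N^{m^k}$ balls of radius $\varepsilon D$.*

Part (b) is a curved analogue of Maurey's lemma [Pi]. Its constants depend neither on the dimension nor on derivatives of the curvature.

**Theorem C.** *A Hadamard space has the compact hull property if every point is the center of a closed ball of positive radius that has this property.*

Thus every counterexample to Gromov's question contains a point all of whose closed balls of positive radius are counterexamples.

### Volume

Let $M$ be an $n$-dimensional Cartan–Hadamard manifold with $-b^2\le K\le-1$. Bowditch [Bow1] proved that the volume of the convex hull of $N$ points is bounded by a polynomial in $N$, regardless of their positions. Borbély [Bor] improved this to a subquadratic bound, which is the best general bound I know. In constant curvature the growth is linear; see Benjamini and Eldan [BE]. The question of linear growth in variable curvature goes back to Bowditch's work.

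**Theorem D.** *Let $M$ be as above, with $n\ge2$. There is $c=c(n,b)$ such that if $A\subset M$ is covered by $N$ balls of radius $1$, then*
$$\operatorname{vol}(\overline{\operatorname{conv}}\,A)\le cN .$$
*If $n\ge3$, then also $\mathcal H^{n-1}(\partial\,\overline{\operatorname{conv}}\,A)\le cN$. In particular, these bounds hold for every set of $N$ points.*

### Method

To compare the total curvatures of nested convex bodies $D\subset\Omega$, Ghomi and Stavroulakis [GS] interpolate between them using
$$u^\lambda=d_\Omega^2+\lambda d_D,\qquad \lambda\to0 .$$
The squared distance detects the outer set. The small multiple of the inner distance keeps the function nondegenerate.

We cast our estimates as a maximum principle for functions of a similar form. Our outer set is an approximation to the hull and is not convex. The inner term supplies enough convexity to absorb the resulting error, and $\lambda$ decreases to zero as the approximation improves. The barriers for Theorems B and C are
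$$d_{A_k}^2+\lambda_k d_o^2\qquad\text{and}\qquad d_{A_k}^2+\lambda_k\sum_j d_{D_j}.$$
Theorem D uses a related two-distance barrier together with a counting argument.

## 2. Preliminaries

Let $X$ be a Hadamard space. We write $B(x,r)$ for the closed ball and $U_r(A)=\{d_A\le r\}$. For $x_0,x_1\in X$, let $x_t=(1-t)x_0\oplus tx_1$, $0\le t\le1$, be the constant-speed geodesic between them.

### Standard facts

The following can be found in [BH, Ch. II.2] and [St]. For all geodesics $x_t,y_t$ and all $p\in X$,
$$d_p^2(x_t)\le(1-t)d_p^2(x_0)+t\,d_p^2(x_1)-t(1-t)\,d(x_0,x_1)^2, \tag{1}$$
$$d(x_t,y_t)\le(1-t)\,d(x_0,y_0)+t\,d(x_1,y_1). \tag{2}$$

By (2), the distance to a convex set is a convex function. Hence $\operatorname{conv}A$ has the same diameter as $A$, and
$$A\subset U_r(A')\quad\Longrightarrow\quad \operatorname{conv}A\subset U_r(\operatorname{conv}A'). \tag{3}$$
By (3) and completeness, $X$ has the compact hull property if and only if every finite set has a totally bounded convex hull.

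Any four points satisfy
$$d(x,q)^2+d(y,z)^2\le d(x,y)^2+d(y,q)^2+d(q,z)^2+d(z,x)^2. \tag{4}$$
To see this, let $w$ be the midpoint of $x$ and $q$, and apply (1) to the right side of $d(y,z)^2\le2d(y,w)^2+2d(z,w)^2$.

The *barycenter* $z$ of a finitely supported probability measure $\nu$ is the unique minimizer of $z\mapsto\int d_z^2\,d\nu$. It lies in the closed convex hull of the support, and
$$\int d_x^2\,d\nu\ \ge\ d(x,z)^2+\int d_z^2\,d\nu\qquad\text{for all }x\in X. \tag{5}$$

### The lower curvature bound

For Theorems A and B, the lower curvature bound enters only through the following standard estimate.

**Lemma 1.** *Suppose the curvature is $\ge-b^2$ on a closed convex set $W\subset X$. Let $x\in W$, let $y_0,y_1\in W\cap B(x,\ell)$, and put $\beta=b^2\ell^2/3$. Then*
$$d_x^2(y_t)\ge(1-t)d_x^2(y_0)+t\,d_x^2(y_1)-(1+\beta)\,t(1-t)\,d(y_0,y_1)^2. \tag{6}$$

*Proof.* First consider a manifold, of any dimension. Let $c:[0,1]\to W$ be the geodesic from $x$ to a point $y\in W\cap B(x,\ell)$, and let $v$ be a unit vector at $y$. The second variation formula gives $\frac12\nabla^2d_x^2(v,v)=I(J,J)$. Here $J$ is the Jacobi field with $J(0)=0$ and $J(1)=v$, and
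$$I(V,V)=\int_0^1\big(|V'|^2-\langle R(V,c')c',V\rangle\big)\,ds .$$

The form $I$ is nonnegative because $K\le0$. Also, $J$ is $I$-orthogonal to all fields vanishing at both ends. So $J$ minimizes $I$ among fields with its boundary values. Comparing with $V(s)=sP(s)$, where $P$ is parallel and $P(1)=v$, gives $I(J,J)\le1+b^2\ell^2/3$. This proves (6).

In the Alexandrov case, apply the result just proved to the comparison triangle of $x,y_0,y_1$ in the plane of curvature $-b^2$. ∎

### Localizing the hull

The next lemma replaces differentiation in our maximum principles. The measures it provides are in the spirit of the convex barycenters of Émery and Mokobodzki [EM].

**Lemma 2.** *Let $C=\operatorname{conv}A$, $x\in C$ and $\ell>0$. Put*
$$Z=\big(A\cap B(x,\ell)\big)\cup\{y\in C: d(x,y)=\ell\}.$$
*Then $x\in\operatorname{conv}Z$. Moreover, there is a finitely supported probability measure $\mu$ on $Z$ such that*
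$$f(x)\le\int f\,d\mu\qquad\text{for every convex } f:B(x,\ell)\to\mathbb R. \tag{7}$$

*Proof.* Write $B=B(x,\ell)$ and $C'=\operatorname{conv}Z\cup(C\setminus B)$. Then $A\subset C'\subset C$.

A segment with endpoints in $C'$ lies in $C$. If it meets $B$, it does so in a closed subsegment. Each endpoint of this subsegment is either an original endpoint lying in $B$, or a point of $C$ at distance $\ell$ from $x$. In both cases it belongs to $\operatorname{conv}Z$. Hence the whole segment lies in $C'$. So $C'$ is convex, $C'=C$, and $x\in\operatorname{conv}Z$.

Now consider the points $y\in B$ for which some finitely supported probability measure $\mu_y$ on $Z$ satisfies $f(y)\le\int f\,d\mu_y$ for all convex $f$ on $B$. This set contains $Z$. It is convex, since $(1-t)\mu_{y_0}+t\mu_{y_1}$ serves for $y_t$. Therefore it contains $x$. ∎

## 3. The dimension-free estimate

Although $d_S^2$ need not be convex, it satisfies an approximate form of (7) once $S$ is replaced by $\operatorname{bar}(S)$ on the left side. The error is only $\beta$ times the gain in (7) for the squared distance to a point.

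**Lemma 3.** *Let $X$ have curvature $\ge-b^2$, and let $x,\ell,\mu$ be as in Lemma 2. Put*
$$\beta=\frac{b^2\ell^2}{3},\qquad \sigma=\frac1{1+\beta}\int d_x^2\,d\mu .$$
*Then for every $p\in X$ and every nonempty $S\subset X$,*
$$d_p^2(x)\le\int d_p^2\,d\mu-\sigma, \tag{8}$$
$$d_{\operatorname{bar}(S)}^2(x)\le\int d_S^2\,d\mu+\beta\sigma. \tag{9}$$

*Proof.* By (1) and (6), the function $d_p^2-d_x^2/(1+\beta)$ is convex on $B(x,\ell)$. Applying (7) to it gives (8).

For (9), choose any map $\pi:\operatorname{supp}\mu\to S$. Let $z\in\operatorname{bar}(S)$ be the barycenter of $\pi_*\mu$, and put $V=\int d(z,\pi y)^2\,d\mu(y)$. Integrate (4) with $q=\pi y$:
$$\int d(x,\pi y)^2d\mu+\int d(y,z)^2d\mu\ \le\ (1+\beta)\sigma+\int d(y,\pi y)^2d\mu+V+d(x,z)^2 .$$
By (5), the first integral on the left is at least $d(x,z)^2+V$. By (8) with $p=z$, the second is at least $d(x,z)^2+\sigma$. Hence
$$d(x,z)^2\le\int d(y,\pi y)^2\,d\mu+\beta\sigma .$$
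Taking the infimum over $\pi$ gives (9). ∎

### Proof of Theorem B(a)

Fix $o\in A$, and put
$$C=\operatorname{conv}A,\qquad A_k=\operatorname{bar}^k(A),\qquad a=8b^2D^2,\qquad \lambda_k=\frac{a}{a+k}.$$
Note that $A\subset A_k$ and that $d_o\le D$ on $C$. We prove by induction that, for all $k\ge1$,
$$u_k:=d_{A_k}^2+\lambda_kd_o^2\ \le\ 2\lambda_kD^2\qquad\text{on }C. \tag{10}$$
This suffices, because $2\lambda_kD^2<16b^2D^4/k$.

*The case $k=1$.* Let $x\in C$, and apply Lemma 2 with $\ell=2D$. Then $\mu$ is supported in $A$, and $\beta=4b^2D^2/3\le a$. By (9),
$$d_{A_1}^2(x)\le\beta\sigma\le\frac{\beta}{1+\beta}D^2\le\lambda_1D^2 .$$
This gives (10).

*The inductive step.* Assume (10) for some $k\ge1$, and write $\lambda=\lambda_{k+1}$. Let $x\in C$, and apply Lemma 2 with $\ell^2=3\lambda/(2b^2)$. Then $\beta=\lambda/2\le1/2$. Adding (9) for $S=A_k$ to $\lambda$ times (8) for $p=o$ gives
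$$u_{k+1}(x)\le\int\big(d_{A_k}^2+\lambda d_o^2\big)\,d\mu-\frac{\lambda\sigma}{2}. \tag{11}$$

Let $\theta=\mu(X\setminus A)$. On $A$ the integrand in (11) is at most $2\lambda D^2$. On the rest of $C$ it is at most $u_k\le2\lambda_kD^2$. Every point of $\operatorname{supp}\mu\setminus A$ is at distance $\ell$ from $x$, so
$$\sigma\ge\tfrac23\theta\ell^2=\theta\lambda/b^2 .$$
Consequently
$$u_{k+1}(x)\le2\lambda D^2+\theta\left(2D^2(\lambda_k-\lambda)-\frac{\lambda^2}{2b^2}\right).$$
Since $k\ge1$, we have $\lambda_k\le2\lambda$. Therefore
$$\lambda_k-\lambda=\frac{\lambda_k\lambda}{a}\le\frac{\lambda^2}{4b^2D^2},$$
and the term in parentheses is nonpositive. This proves (10) for $k+1$. ∎

### Proof of Theorem B(b)

We use Sturm's inductive means [St]. Given $q_1,\dots,q_m$, set
$$s_1=q_1,\qquad s_{j+1}=\tfrac{j}{j+1}s_j\oplus\tfrac1{j+1}q_{j+1}.$$
Let $T(S)$ be the set of all $s_m$ obtained from $q_1,\dots,q_m\in S$. We first recall why
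$$\operatorname{bar}(S)\subset U_{D/\sqrt m}(T(S))\qquad\text{whenever }\operatorname{diam}S\le D. \tag{12}$$

Let $z$ be the barycenter of a measure $\nu$ on $S$, and let $V=\int d_z^2\,d\nu\le D^2$. Choose $q_1$ with $d(z,q_1)^2\le V$. Given $s_j$, put $t=1/(j+1)$, average (1) over $q_{j+1}$ with respect to $\nu$, and use (5). This shows that some $q_{j+1}\in S$ satisfies
$$d(z,s_{j+1})^2\le(1-t)^2d(z,s_j)^2+t^2V .$$
Inductively $d(z,s_j)^2\le V/j$, which proves (12).

By (2), $S\subset U_r(S')$ implies $T(S)\subset U_r(T(S'))$. Each $A_j$ lies in $\overline{\operatorname{conv}}\,A$, so it has diameter at most $D$. Iterating (12) therefore gives
$$A_k\subset U_{kD/\sqrt m}(T^k(A)).$$

With the stated $k$ and $m$, both $4bD^2/\sqrt k$ and $kD/\sqrt m$ are at most $\varepsilon D/2$. By part (a), every point of $\operatorname{conv}A$ is at distance less than $\varepsilon D$ from $T^k(A)$. Each point of $T^k(A)$ is determined by an $m^k$-tuple of points of $A$ and lies in their convex hull. Both assertions follow. ∎

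## 4. The compact hull property is local

**Lemma 4.** *Let $X$ satisfy the hypothesis of Theorem C, and let $S\subset X$ be nonempty, compact and convex. There is $\varepsilon>0$ such that every compact $A\subset U_\varepsilon(S)$ has a totally bounded convex hull.*

*Proof.* By compactness of $S$, choose $\varepsilon>0$ so that $B(p,8\varepsilon)$ has the compact hull property for every $p\in S$. Let $p_1,\dots,p_J\in S$ be an $\varepsilon$-net of $S$, and put
$$D_j=B(p_j,2\varepsilon),\qquad B_j=B(p_j,8\varepsilon),\qquad \phi=\sum_{j=1}^Jd_{D_j}.$$

Enlarging $A$, we may assume $S\subset A$. The set $C=\operatorname{conv}A$ lies in $U_\varepsilon(S)$, so the balls $D_j$ cover it. As in the Schwarz alternating method, define
$$A_0=A,\qquad A_{k+1}=A_k\cup\bigcup_{j=1}^J\overline{\operatorname{conv}}\,(A_k\cap B_j).$$
Each $A_k$ is compact, by the choice of $\varepsilon$. Set
$$L=\varepsilon+\sup_C\phi<\infty,\qquad \lambda_k=\varepsilon\Big(\frac{L}{L+\varepsilon}\Big)^k .$$
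We claim that
$$u_k:=d_{A_k}^2+\lambda_k\phi\ \le\ \lambda_kL\qquad\text{on }C. \tag{13}$$

For $k=0$ this holds because $d_A\le d_S\le\varepsilon$ on $C$. Assume it for $k$. Let $x\in C$, choose $j$ with $x\in D_j$, and take $\mu$ from Lemma 2 with $\ell=5\varepsilon$. Put $\theta=\mu(X\setminus A)$.

Each $y\in\operatorname{supp}\mu$ satisfies $d(y,p_j)\le7\varepsilon$ and $d_{A_k}(y)\le\varepsilon$. So a nearest point to $y$ in $A_k$ lies in $B_j$. With $H=\overline{\operatorname{conv}}\,(A_k\cap B_j)$, it follows that $d_H(y)\le d_{A_k}(y)$. Since $d_H^2$ is convex and $H\subset A_{k+1}$, (7) gives
$$d_{A_{k+1}}^2(x)\le d_H^2(x)\le\int d_{A_k}^2\,d\mu. \tag{14}$$

Next, $d_{D_j}(x)=0$, whereas $d_{D_j}\ge\varepsilon$ at all points at distance $5\varepsilon$ from $x$. Applying (7) to the other summands of $\phi$, we get
$$\phi(x)\le\int\phi\,d\mu-\theta\varepsilon. \tag{15}$$

The function $d_{A_k}^2+\lambda_{k+1}\phi$ is at most $\lambda_{k+1}L$ on $A$, and at most $\lambda_kL$ on $C$. So (14) and (15) yield
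$$u_{k+1}(x)\le(1-\theta)\lambda_{k+1}L+\theta\lambda_kL-\theta\lambda_{k+1}\varepsilon=\lambda_{k+1}L .$$
This proves (13).

Thus $C$ lies within $\sqrt{\lambda_kL}$ of the compact set $A_k$. Since $\lambda_k\to0$, the set $C$ is totally bounded. ∎

### Proof of Theorem C

Let $F\subset X$ be nonempty and compact, and fix $o\in F$. For $t\in[0,1]$ put
$$F_t=\{(1-t)o\oplus tx:\ x\in F\}.$$
These sets are compact, and the Hausdorff distance between $F_s$ and $F_t$ is at most $|s-t|\operatorname{diam}F$.

Let $\mathcal T$ be the set of $t$ for which $\operatorname{conv}F_t$ is totally bounded. It contains $0$. It is closed by (3). It is open in $[0,1]$ by Lemma 4, applied to $S=\overline{\operatorname{conv}}\,F_t$. Hence $1\in\mathcal T$, and $\overline{\operatorname{conv}}\,F$ is compact. ∎

### Proof of Theorem A

On a manifold, the curvature tensor is a continuous field of bounded multilinear maps, so the sectional curvature is bounded near each point. Thus, in both cases of the theorem, every point is the center of a closed ball $W$ on which the curvature is $\ge-b^2$ for some $b>0$.

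The ball $W$ is itself a Hadamard space, and it satisfies (6) by Lemma 1. The proof of Theorem B used nothing more. So finite subsets of $W$ have totally bounded hulls, and $W$ has the compact hull property. Theorem C completes the proof. ∎

## 5. Linear volume growth

In this section $M$ has finite dimension $n\ge 2$ and $-b^2\le K\le-1$. The letter $c$ denotes positive constants depending only on $n$ and $b$.

We use one result of Bowditch, which rests on a construction of Anderson [An]. A set $Y$ is *$1$-quasiconvex* if every segment with endpoints in $Y$ lies in $U_1(Y)$.

**Proposition 5** ([Bow2, Prop. 2.5.4]). *There is $r_0=r_0(n,b)$ such that every closed $1$-quasiconvex set $Y\subset M$ satisfies $\overline{\operatorname{conv}}\,Y\subset U_{r_0}(Y)$.*

Exponential tapering of hulls along geodesics also appears in [Bow1]. We need the following form of it.

**Lemma 6.** *Let $G$ be a complete geodesic and $x\in\operatorname{conv}A$. Suppose that $B(x,\ell)$ is disjoint from $A$, and that $\operatorname{conv}A\cap B(x,\ell)\subset U_r(G)$. Then*
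$$d_G(x)\le2\sinh(r)\,e^{-\ell/(2b)} .$$

*Proof.* Put $\alpha=1/(2b)$, $f=\sinh d_G$ and $h=\cosh(\alpha d_x)$. Let $g$ be the metric tensor.

Off $G$, Hessian comparison for $K\le-1$ gives $\nabla^2d_G\ge\tanh(d_G)\,g$ on $(\nabla d_G)^\perp$. Hence $\nabla^2f\ge fg$ there.

The function $h$ is smooth. Comparison for $K\ge-b^2$ gives $\nabla^2d_x\le b\coth(bd_x)\,g$ on $(\nabla d_x)^\perp$. Since $\alpha\le b$,
$$\nabla^2h\le\max\{\alpha^2,\ \alpha b\tanh(\alpha d_x)\coth(bd_x)\}\,hg\le\tfrac12hg .$$
By continuity, the bound $\nabla^2h\le\frac12hg$ also holds at $x$.

Suppose that $f/h$ has a positive interior maximum $\lambda$ along a unit-speed geodesic. Then $f-\lambda h$ has a maximum at the same point. But its second derivative there is at least $f-\lambda h/2=f/2>0$, a contradiction. Therefore each set $\{f\le\lambda h\}$, $\lambda\ge0$, is convex.

For $\lambda=\sinh r/\cosh(\alpha\ell)$, this set contains the set $Z$ of Lemma 2. Hence it contains $x$. As $h(x)=1$, we obtain $d_G(x)\le\sinh d_G(x)\le\lambda$, which gives the claim. ∎

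### Proof of Theorem D

Let $A\subset\bigcup_{i=1}^NB(q_i,1)$ and $C=\overline{\operatorname{conv}}\,A$. Let $\gamma_i:[0,L_i]\to M$ be the unit-speed segment from $q_1$ to $q_i$, and let $Y$ be the union of these segments.

Triangles in $M$ are $\log(1+\sqrt2)$-slim, so $Y$ is $1$-quasiconvex. By Proposition 5 and (3),
$$C\subset U_{r_0+1}(Y).$$

**Step 1: a net carried by at most $N$ segments.** For integers $k\ge0$ we choose sets $I_k\subset\{i:L_i\ge k\}$ inductively, starting from $I_{-1}=\emptyset$. Let $I_k$ be maximal subject to two conditions:

- it contains $\{i\in I_{k-1}:L_i\ge k\}$;
- $d(\gamma_i(k),\gamma_j(k))\ge1$ for all distinct $i,j\in I_k$.

This is possible because $d(\gamma_i(t),\gamma_j(t))$ is nondecreasing in $t$. If an index $i$ is ever chosen, it belongs to $I_k$ exactly for $a_i\le k\le\lfloor L_i\rfloor$, for some integer $a_i\ge0$.

Put $P=\{\gamma_i(k):k\ge0,\ i\in I_k\}$. Whenever we write $\gamma_i(k)\in P$, we mean that $i\in I_k$. By maximality, $Y\subset U_2(P)$. So, with $r=r_0+3$,
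$$C=\bigcup_{p\in P}C_p,\qquad C_p:=C\cap B(p,r). \tag{16}$$

Let $E$ consist of all the points $q_i$ and all the starting points $\gamma_i(a_i)$. Then $|E|\le2N$.

**Step 2: separation.** We claim that if $s\ge1$ is an integer, $\gamma_i(k),\gamma_j(l)\in P$ and $i\ne j$, then
$$d(\gamma_i(k),\gamma_j(l))\le s\quad\Longrightarrow\quad\min\{k-a_i,\ l-a_j\}<2s. \tag{17}$$

Suppose instead that the distance is at most $s$ and both differences are at least $2s$. We may assume $k\le l$. Then $l-k\le s$, so $d(\gamma_i(k),\gamma_j(k))\le2s$. Also $k-s\ge a_i$ and $k-s\ge l-2s\ge a_j$, so $i,j\in I_{k-s}$.

Comparison with an isosceles triangle in the hyperbolic plane gives
$$\sinh\frac{d(\gamma_i(k-s),\gamma_j(k-s))}{2}\le\frac{\sinh(k-s)}{\sinh k}\,\sinh s\le e^{-s}\sinh s<\frac12 .$$
Thus $d(\gamma_i(k-s),\gamma_j(k-s))<1$, contrary to the definition of $I_{k-s}$. This proves (17).

**Step 3: counting.** For every integer $s\ge1$,
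$$\#\{p\in P:\ d_E(p)\le s\}\le10\,sN. \tag{18}$$

Indeed, at most $4sN$ points $\gamma_i(k)\in P$ have $k-a_i<4s$. Among the remaining points, those within $s$ of a fixed $e\in E$ are within $2s$ of one another. By (17) they all have the same index $i$, so there are at most $2s+1$ of them. The total is at most $4sN+2N(2s+1)\le10sN$.

**Step 4: thinness.** We claim that for each $p\in P$ there is a complete geodesic $G$ through $p$ such that
$$C_p\subset U_{\delta_p}(G),\qquad \delta_p:=\min\{r,\ c\,e^{-d_E(p)/(6b)}\}. \tag{19}$$

Write $p=\gamma_i(k)$, let $G$ be a complete geodesic containing $\gamma_i$, and put $s=\lfloor d_E(p)/3\rfloor$. Clearly $C_p\subset U_r(G)$. Taking $c$ large, we may therefore assume that $\ell:=s-2r-1$ is positive.

Every $\gamma_j(l)\in P$ within $s$ of $p$, including $p$ itself, is at distance at least $2s$ from $E$. In particular $l-a_j\ge2s$ and $k-a_i\ge 2s$. By (17), $j=i$. It now follows from (16) that
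$$C\cap B(p,s-r)\subset U_r(G).$$
The ball $B(p,s-r)$ is disjoint from $A$, since $d_A(p)\ge3s-1$.

For $x\in\operatorname{conv}A\cap B(p,r+1)$ we have $B(x,\ell)\subset B(p,s-r)$. Lemma 6 then gives $d_G(x)\le2\sinh(r)\,e^{-\ell/(2b)}$. Every point of $C_p$ is a limit of such points $x$, and $\ell\ge d_E(p)/3-2r-2$. This proves (19).

**Step 5: summation.** By (19), $C_p$ is covered by at most $3r/\delta_p$ open balls of radius $2\delta_p$ centered on $G$. Since $\delta_p\le r$ and $K\ge-b^2$, each such ball has volume at most $c\delta_p^n$ and boundary area at most $c\delta_p^{n-1}$. Hence
$$\operatorname{vol}(C_p)\le c\,\delta_p^{n-1}.$$

If $C_p$ is nonempty, the nearest-point projection onto it is $1$-Lipschitz. Each $z\in\partial C_p$ is the origin of an outward normal ray, all of whose points project to $z$. This ray meets the boundary of one of the covering balls. So $\partial C_p$ is contained in the projection of those spheres, and
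$$\mathcal H^{n-1}(\partial C_p)\le c\,\delta_p^{n-2}.$$

Finally, (18) and (19) give
$$\sum_{p\in P}\delta_p\le c\sum_{s\ge1}10\,sN\,e^{-(s-1)/(6b)}\le cN .$$
By (16), the sets $C_p$ cover $C$, and their boundaries cover $\partial C$. Since $\delta_p\le r$, summing over $p$ proves the volume bound for $n\ge2$ and the area bound for $n\ge3$. ∎

## 6. Remarks

1. Applying Theorem D with the centers forming a maximal $1$-separated subset of $A$ gives
$$\operatorname{vol}(\overline{\operatorname{conv}}\,A)\le c\operatorname{vol}(U_1(A))$$
for every $A\subset M$. For hyperbolic space, see [BE].

2. The linear order in Theorem D is optimal even for finite sets. In the upper half-space model of $\mathbb H^n$, the hull of $\infty$ and the ideal points $\{0,\dots,k\}^{n-1}$ contains $k^{n-1}$ congruent ideal pyramids with disjoint interiors. Approximating these vertices by points of $\mathbb H^n$ gives hulls of $N=(k+1)^{n-1}+1$ points with volume at least a constant multiple of $N$.

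3. I do not claim that the exponent $m^k$ in Theorem B is optimal. I also do not know whether a covering bound depending only on $N$ and $\varepsilon$ holds uniformly over all Cartan–Hadamard manifolds. The continuity argument for Theorem A gives compactness in each manifold, but no such uniform bound.
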